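\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\newtheorem{definition}{Definition}
\newcommand{\Ftwo}{\mathbb F_2}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Pf}{Pf}
\title{Real Principal-Minor Detectors:\\ Finitely Many Obstructions and a Support Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A real detector of a symmetric matrix \(A\) over \(\Ftwo\) is a real matrix
with the same \(0/1\) principal minors. Deng and Zhang showed that one
exists exactly when the bordered lift of \(A\) has a principally unimodular
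signing. We prove that this property has finitely many obstructions: if
\(A\) has no real detector, then some minor of \(A\) of order at most
\(250\,000\) has none. Consequently, regular even delta-matroids have
finitely many excluded minors. We also prove that \(A\) has a real detector
as soon as some matrix \(K+ss^T\), with \(K\) skew-symmetric over a field
of characteristic other than two, has the same nonsingular principal
submatrices as \(A\). Equivalently, a binary even delta-matroid with a
skew-symmetric representation over such a field is regular. There are only
finitely many minimal undetectable ribbon bouquets, and the question whether
Hurwitz stability implies detectability reduces to a finite computation.
\end{abstract}

\section{Introduction}\label{sec:introduction}

The spanning quasi-trees of a ribbon bouquet correspond to the nonsingular
principal submatrices of a symmetric binary matrix. One can count them by a
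determinant whenever a real matrix has the same \(0/1\) principal minors.
Such a matrix exists for orientable bouquets \cite{MMN} and for
pseudo-orientable bouquets, while Ding and Kim found infinitely many
bouquets without one \cite{DK}. Whistler conjectured that its existence is
equivalent to a signing property of a lifted matrix
\cite[Conjecture~6.2]{Whistler}. Deng and Zhang proved this for all
symmetric binary matrices \cite[Theorem~1]{DZ}.

Their theorem identifies detectability with regularity of an even
delta-matroid, so it remains to say which even delta-matroids are regular.
For matroids Tutte gave two answers \cite{Tutte}. A binary matroid is
regular if and only if it has no Fano or dual Fano minor, and if and only
if it is representable over some field of characteristic other than two.
Less is known for even delta-matroids. Bouchet, Cunningham, and Geelen
proved that unimodular signings of prime graphs are essentially unique
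\cite{BCG}. Geelen showed that representability over both \(\Ftwo\) and
\(\F_3\) implies regularity \cite[Theorem~4.13]{Geelen}. Jin and Kim
replaced \(\F_3\) by an ordered field, provided that a certain four-element
minor is absent \cite{JK}. Finite lists of obstructions are known for two
smaller classes, circle graphs \cite{GO} and pseudo-orientable ribbon graphs
\cite{POminors}. To our knowledge, it was not known whether regularity has
finitely many obstructions.

We prove that it does, and we extend Tutte's field criterion to all binary
even delta-matroids. All index sets are finite. We write \(M[X,Y]\) for a
submatrix and \(M[X]=M[X,X]\), with \(\det M[\varnothing]=1\). The
determinant over \(\Ftwo\), read as an integer \(0\) or \(1\), is
\(\det_2\). Skew-symmetric matrices have zero diagonal, and graphs are
identified with their adjacency matrices over \(\Ftwo\).

\begin{definition}
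Let \(A=A^T\in\Ftwo^{E\times E}\). A set \(F\subseteq E\) is feasible if
\(\det_2A[F]=1\). A minor of \(A\) is a matrix \((A*F)[X]\), where \(F\) is
feasible, \(X\subseteq E\), and \(*\) is the pivot operation recalled in
Section~\ref{sec:preliminaries}. A real detector of \(A\) is a matrix
\(M\in\mathbb R^{E\times E}\) with \(\det M[X]=\det_2A[X]\) for all \(X\).
If \(t\) is the column of diagonal entries of \(A\), the bordered lift of
\(A\) is the graph
\[
 A^\sharp=\begin{pmatrix}A+tt^T&t\\t^T&0\end{pmatrix}
\]
on \(E\) together with one new vertex \(p\).
\end{definition}

\begin{definition}
An integer skew-symmetric matrix is principally unimodular (PU) if all its
principal minors are \(0\) or \(1\). A PU signing of a graph \(G\) is a PU
matrix congruent to \(G\) modulo \(2\), and \(G\) is PU-orientable if it
has one. A representation of \(G\) over a field is a skew-symmetric matrix
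over that field whose nonsingular principal submatrices are indexed by
exactly the feasible sets of \(G\).
\end{definition}

\begin{theorem}\label{thm:main}
Put \(n_0=250\,000\). For \(A=A^T\in\Ftwo^{E\times E}\), the following
conditions are equivalent.
\begin{enumerate}
\item \(A\) has a real detector.
\item \(A^\sharp\) is PU-orientable.
\item Every minor of \(A\) of order at most \(n_0\) has a real detector.
\item Over some field of characteristic other than two, there are a
skew-symmetric matrix \(K\) and a column \(s\) such that \((K+ss^T)[X]\) is
nonsingular exactly when \(X\) is feasible for \(A\).
\end{enumerate}
\end{theorem}

The equivalence of conditions 1 and 2 is the theorem of Deng and Zhang,
which we use. Conditions 3 and 4 are new. Condition 4 weakens their normal
form \(K+tt^T\): it prescribes neither the entries nor the values of the
nonzero minors. Both conditions come from the following statement, in which
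an obstruction is a graph that is not PU-orientable although all its
minors of smaller order are.

\begin{theorem}\label{thm:graphs}
\leavevmode
\begin{enumerate}
\item[(a)] Every obstruction has at most \(n_0\) vertices.
\item[(b)] Every graph with a representation over a field of characteristic
other than two is PU-orientable.
\end{enumerate}
\end{theorem}

We do not determine the list of obstructions, and we do not expect \(n_0\)
to be close to optimal. Example~\ref{ex:wheel} shows that it cannot be
replaced by \(7\). We also do not settle the question of Deng and Zhang on
Hurwitz stability, but Corollary~\ref{cor:hurwitz} reduces it to matrices
of bounded order.

The proof deletes two vertices and combines the signings of the two
resulting graphs. This strategy comes from Gerards's proof of Tutte's
theorem \cite{Gerards} and from the work of Geelen, Gerards, and Kapoor on
quaternary matroids \cite{GGK}. Section~\ref{sec:prime} finds the two
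vertices, using theorems of Kim and Oum \cite{KO}.
Section~\ref{sec:defects} shows that a failure of the combined signing is
visible on eight vertices. Section~\ref{sec:neutral} places those vertices
in a minor of bounded size in which the signs are forced. It uses the
blocking sequences of \cite{Geelen,BCG}. Geelen, Hlin\v{e}n\'y, and Whittle
shortened such sequences for matroids over finite fields \cite{GHW}; we
shorten them by a transfer-matrix argument that preserves signs.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Pivots and Pfaffians}

If \(K[F]\) is nonsingular, the pivot of \(K\) on \(F\) is defined, with
\(F\) listed first, by
\[
 \begin{pmatrix}B&C\\C'&D\end{pmatrix}*F=
 \begin{pmatrix}B^{-1}&-B^{-1}C\\C'B^{-1}&D-C'B^{-1}C\end{pmatrix}.
\]
We use the standard identities
\begin{equation}\label{eq:tucker}
 \det(K*F)[X]=\frac{\det K[F\triangle X]}{\det K[F]},\qquad
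 (K*F)*F'=K*(F\triangle F').
\end{equation}
Pivots preserve skew-symmetry. By \eqref{eq:tucker}, detectors, PU signings
and representations pass to minors. A symmetric binary matrix is determined
by its feasible sets. The graphs \(G*F\) are called pivot-equivalent to
\(G\), and the minors of a graph are its usual pivot-minors.

We write \(X+y\) and \(X-y\) for adding and removing an element, and
\(K-y\) for deleting an index. When a skew-symmetric \(K\) is understood,
\(\Pf(X,a,b)\) is the Pfaffian on \(X\) followed by \(a\) and \(b\), and
similarly for other lists. Pfaffians of odd order are zero. By a classical
identity of Cayley, \(\det K[S+a,S+b]\) equals
\(\pm\Pf(S)\Pf(S,a,b)\) for even \(|S|\) and \(\pm\Pf(S,a)\Pf(S,b)\) for
odd \(|S|\). Hence
\begin{equation}\label{eq:cayley}
 \det K[S+a,S+b]\in\{0,\pm1\}\quad\text{if \(K\) is PU.}
\end{equation}

A scaling of \(K\) is a matrix \(DKD\) with \(D\) diagonal and invertible.
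It is a switching if \(D\) has diagonal entries \(\pm1\). A representation
of \(G\) is standard if, over the algebraic closure, it is a scaling of a
PU signing of \(G\). Pivots preserve this property.

\subsection{Splits and uniqueness of signings}

A cut of a skew-symmetric matrix \(K\) is a partition \((X_1,X_2)\) of its
indices with \(|X_1|,|X_2|\ge2\) and
\(\operatorname{rank}K[X_1,X_2]\le1\). For integer matrices the rank is
taken over \(\mathbb Q\). A split of a graph is a cut of its adjacency
matrix over \(\Ftwo\). We call a graph prime if it has at least four
vertices and no split. Two vertices are twins if no third vertex is
adjacent to exactly one of them. A prime graph is \(2\)-connected, has no
twins, and has at least five vertices. Pivots preserve splits, connectedness
and bipartiteness. See \cite[Sections~1--2]{KO} for these facts.

The next two lemmas are essentially due to Bouchet, Cunningham, and Geelen
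\cite{BCG}. We need the second in terms of cuts.

\begin{lemma}\label{lem:join}
Let \((X_1,X_2)\) be a split of \(G\), and let \(y_1y_2\) be an edge with
\(y_i\in X_i\). If \(G[X_1+y_2]\) and \(G[X_2+y_1]\) are PU-orientable,
then \(G\) has a PU signing of which \((X_1,X_2)\) is a cut.
\end{lemma}

\begin{proof}
Let \(K_1,K_2\) be the two signings. Put \(K[X_i]=K_i[X_i]\) and
\(K[X_1,X_2]=K_1[X_1,y_2]K_2[y_1,X_2]\). Let \(Y_i\subseteq X_i\). Since the
cross block has rank one, \(\Pf K[Y_1\cup Y_2]\) is
\(\pm\Pf K_1[Y_1]\Pf K_2[Y_2]\) for even \(|Y_1|\), and
\(\pm\Pf K_1[Y_1+y_2]\Pf K_2[Y_2+y_1]\) for odd \(|Y_1|\).
\end{proof}

Graphs with at most three vertices are PU-orientable, and so are disjoint
unions of PU-orientable graphs. Thus every obstruction is prime.

\begin{lemma}\label{lem:unique}
Let \(K\) be a PU signing of a connected graph \(G\) with at least four
vertices. Then \(G\) is prime if and only if \(K\) has no cut. In that case
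every PU signing \(L\) of \(G\) is a switching of \(K\) or \(-K\). If
moreover \(L[P]=K[P]\), where \(G[P]\) is connected and nonbipartite, then
\(L\) is obtained from \(K\) by switching vertices outside \(P\).
\end{lemma}

\begin{proof}
A cut of \(K\) is a split of \(G\). Conversely, suppose that \(K\) has no
cut. Loewy's theorem \cite{Loewy}, also contained in
\cite[Theorem~1.1]{CGGR}, concerns an irreducible matrix of order at least
four having no partition, with both parts of size at least two, whose two
cross blocks have rank at most one. It states that any matrix with the same
principal minors is diagonally similar to this matrix or to its transpose.
All PU signings of \(G\) have the same principal minors, and their nonzero
entries are \(\pm1\). Hence each has the form \(L=\pm DKD\) for a switching
\(D\), and has no cut. By Lemma~\ref{lem:join}, \(G\) has no split.

If \(L[P]=K[P]\), an odd cycle in \(G[P]\) excludes the minus sign, and
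connectedness makes \(D\) constant on \(P\).
\end{proof}

\subsection{Adding one vertex to a prime graph}

\begin{lemma}\label{lem:one-vertex}
Suppose that \(G[P]\) is prime and that \(y\notin P\) has a neighbour in
\(P\). Then \(G[P+y]\) has at most one split. If it has one, then one side
is \(\{y,w\}\) for some \(w\in P\), and \(y\) is pendant at \(w\) or is a
twin of \(w\) in \(G[P+y]\). In the twin case, every representation \(L\)
of \(G[P+y]\) has proportional rows \(L[y,P-w]\) and \(L[w,P-w]\).
\end{lemma}

\begin{proof}
Since \(G[P]\) is prime, the side of a split containing \(y\) is a pair
\(\{y,w\}\). The row of \(w\) on \(P-w\) is nonzero, so the row of \(y\)
there is zero or equal to it. If \(\{y,w'\}\) were the side of another
split, submodularity of the cut rank would make \(\{w,w'\}\) a side of a
split of \(G[P]\).

In the twin case, let \(C\) be the neighbourhood of \(w\) in \(P\), and put
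\(\rho(x)=L_{yx}/L_{wx}\) for \(x\in C\). We have \(\rho(x)=\rho(x')\) in two
situations. If \(x,x'\) are nonadjacent, this holds because
\(\{y,w,x,x'\}\) is infeasible. If they have a common neighbour
\(z\in P\setminus(C+w)\), it holds because \(\{y,x,x',z\}\) and
\(\{w,x,x',z\}\) are infeasible.

Suppose that \(\rho\) is not constant. Let \(C_1\) be one of its level sets
and let \(C_2=C\setminus C_1\). All edges between \(C_1\) and \(C_2\) are
present. Remove them from \(G[P-w]\). If a path from \(C_1\) to \(C_2\)
remains, take a shortest one, with ends \(x,x'\). Its interior avoids
\(C\). Pivot on all its interior vertices if their number is even, and on
all but the last otherwise. The rows of \(y\) and \(w\) do not change,
while \(x,x'\) become nonadjacent or have a common neighbour outside
\(C+w\). Either outcome is a contradiction. If no path remains, then
\(P-w=P_1\sqcup P_2\) with \(C_i\subseteq P_i\), and the only edges between
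\(P_1\) and \(P_2\) join \(C_1\) to \(C_2\). The larger \(P_i\) is then a
side of a split of \(G[P]\), again a contradiction.
\end{proof}

Two vertices \(y,w\) are adjacent twins exactly when the feasible sets are
closed under \(X\mapsto X\triangle\{y,w\}\). Pivots therefore preserve
this relation.

\section{Reductions of prime graphs}\label{sec:prime}

\subsection{Choosing two vertices}

For a vertex \(x\) with a neighbour \(x'\), put \(G/x=(G*\{x,x'\})-x\).
This is well defined up to pivot-equivalence. Call \(x\) non-pivotal if
\(G-x\) or \(G/x\) is prime. Kim and Oum proved that a prime graph has at
least two non-pivotal vertices unless it is pivot-equivalent to a cycle
\cite[Theorem~1.3]{KO}. They also proved that it has at least three unless
it is pivot-equivalent to a union of at least two internally disjoint paths
between two vertices with no common neighbour \cite[Theorem~1.6]{KO}.

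\begin{lemma}\label{lem:trichotomy}
Every prime graph is pivot-equivalent to a graph \(G\) with a vertex \(v\)
such that one of the following holds.
\begin{enumerate}
\item[(A)] \(G-v\) is bipartite.
\item[(B)] \(G-v\) is an odd cycle of length at least five.
\item[(C)] \(G-v\) is prime, and \(G-v-u\) is prime and nonbipartite for
some vertex \(u\).
\end{enumerate}
\end{lemma}

\begin{proof}
Cycles satisfy (A). Otherwise we may pivot so that \(H=G-v\) is prime. We
may assume that \(H\) is nonbipartite and is not pivot-equivalent to a
cycle. It suffices to find a vertex \(u\) such that \(H-u\) or \(H/u\) is
prime and nonbipartite.

Suppose first that \(H\) has three non-pivotal vertices \(u_1,u_2,u_3\).
Pivoting on an edge \(u_iw\) interchanges \(H-u_i\) and \(H/u_i\). It
changes \(H-u_j\) only by a pivot if \(u_j\notin\{u_i,w\}\). First arrange
that \(H-u_1\) is prime. This graph has minimum degree at least two, so we
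can then arrange in turn that \(H-u_2\) and \(H-u_3\) are prime too. Assume
that all three are bipartite. The graph \(H-u_i-u_j\) is connected, so its
bipartition extends to both \(u_i\) and \(u_j\). Hence every odd cycle of
\(H\) uses the edge \(u_iu_j\), and the triangle \(u_1u_2u_3\) is the only
odd cycle. But \(H\) is \(2\)-connected, so a path with nonempty interior
outside the triangle joins two of its vertices. This gives another odd
cycle, a contradiction.

Otherwise we may assume that \(H\) consists of at least three internally
disjoint paths between vertices \(x\) and \(y\), none of length two. Each
internal vertex \(z\) has degree two and has a neighbour of degree two, so
\(H-z\) and \(H/z\) have pendant vertices. Thus the two non-pivotal
vertices are \(x\) and \(y\). Since \(H-x\) has a pendant vertex, \(H/x\)
is prime. Choose two of the paths with lengths of opposite parity,
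including the path of length one if there is one. Let \(x'\) be the
neighbour of \(x\) on a third path. In \((H*\{x,x'\})-x\), the two chosen
paths still form an odd cycle, with \(x'\) in place of \(x\).
\end{proof}

\subsection{A bipartite graph with one more vertex}

A bipartite graph is PU-orientable exactly when its biadjacency matrix has
a totally unimodular signing. We use three classical facts about a binary
matrix \(B\); see \cite{Tutte,Gerards} and \cite[Section~6.6]{Oxley}.
\begin{itemize}
\item A totally unimodular signing of \(B\) is unique up to changing signs
of rows and columns.
\item If \(B\) has no such signing, then its bipartite graph has a minor on
seven vertices that is not PU-orientable.
\item A matrix over a field of characteristic other than two with the same
nonsingular square submatrices as \(B\) arises from such a signing by
scaling rows and columns.
\end{itemize}

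\begin{lemma}\label{lem:bipartite}
Let \(G\) be prime, and suppose that \(G-v\) is bipartite. If \(G\) is an
obstruction, it has at most seven vertices. Every representation of \(G\)
in characteristic other than two is standard.
\end{lemma}

\begin{proof}
For an independent set \(I\), let \(G_I\) consist of all vertices and the
edges meeting \(I\). Consider any skew-symmetric matrix supported on \(G\).
Its Pfaffian on \(X\) vanishes if \(|X\cap I|>|X\setminus I|\). If these
sizes are equal, the Pfaffian is, up to sign, the minor with rows
\(X\cap I\) and columns \(X\setminus I\). Thus PU signings and
representations of \(G\) restrict to those of \(G_I\). Apply the same
observation to the sets \(F\triangle\{i,j\}\), where \(F\) is feasible in
\(G_I\). It shows that \(I\triangle F\) is independent in \(G*F\) and that
\((G*F)_{I\triangle F}=G_I*F\). So if \(G_I\) is not PU-orientable, then
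\(G\) has a minor on seven vertices that is not PU-orientable.

Let \(I,J\) be the classes of the connected graph \(G-v\). If \(G_I\) and
\(G_J\) have PU signings, switch them to agree on \(G-v\). Their union
\(K\) is PU. Indeed, a set \(X\ni v\) with nonzero Pfaffian has
\(|X\cap I|-|X\cap J|=\pm1\), and its Pfaffian is then one of the signing
of \(G_I\) or of \(G_J\). This proves the first assertion.

Let \(L\) be a representation as stated, over an algebraically closed
field. Its restrictions to \(G_I\) and \(G_J\) are standard, so \(K\)
exists. Scale \(L\) to agree with \(K\) on \(G-v\). By connectedness,
\(L[v,I]\) and \(L[v,J]\) are nonzero multiples of \(K[v,I]\) and
\(K[v,J]\). Scaling \(I\) by \(d\), \(J\) by \(d^{-1}\), and \(v\) by
\(d'\), for suitable \(d,d'\), makes both multipliers equal to \(1\).
\end{proof}

\subsection{An odd cycle with one more vertex}

Suppose that \(G-v\) is a cycle of length \(m=2h+1\ge5\). Label it by
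\(\Z_m\) so that \(i\) is adjacent to \(i\pm h\). A nonempty subset of
\(\Z_m\) has a gap between each two cyclically consecutive members, and the
lengths of its gaps sum to \(m\). Call a gap long if its length is at least
\(h\). Let \(C\) be the neighbourhood of \(v\).

\begin{lemma}\label{lem:wheel}
Suppose that \(C\ne\varnothing\). Then \(G\) fails to be PU-orientable
exactly when \(|C|\) is odd and \(C\) has no long gap. If \(G\) is an
obstruction, then \(m\le49\). If \(G\) is prime, every representation of
\(G\) in characteristic other than two is standard.
\end{lemma}

\begin{proof}
We may normalize the cycle by \(K_{i,i+h}=1\). This uses switching and
negation for a signing, and scaling for a representation. Let \(c\) be the
row of \(v\). For odd \(X\subseteq\Z_m\), the coefficients of the \(c_i\)
in \(\Pf(X,v)\) form a kernel vector of \(K[X]\). If \(X=\Z_m\), this vector
is constant. Otherwise it vanishes unless \(G[X]\) has exactly one path
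component of odd order, in which case it is constant on the alternate
vertices of that path and zero elsewhere. Thus the Pfaffians that involve
\(v\) are, apart from zeros and signs, the sums
\begin{equation}\label{eq:intervals}
 \sum_{i\in I}c_i,\qquad
 I=\Z_m\ \text{ or \(I\) a cyclic interval with at most \(h\) elements.}
\end{equation}
In a PU signing or a representation, the values of \(c\) at the ends of a
gap that is not long are therefore opposite. In characteristic other than
two this is impossible if \(|C|\) is odd and no gap is long. In all other
cases, choose alternating signs on \(C\), starting after a long gap if there
is one. All sums \eqref{eq:intervals} then lie in \(\{0,\pm1\}\). This
proves the first assertion.

It also shows that a representation is standard if at most one gap is long.
If two gaps are long, then \(C=\{i,i+h\}\) or \(C=\{i,i+1,i+h+1\}\). In the
first case the sum over \(\Z_m\) gives \(c_i=-c_{i+h}\), so the
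representation is standard. In the second case \(v\) is a twin of
\(i+h+1\), and \(G\) is not prime.

Finally, let \(m\ge51\), and suppose that \(G\) is not PU-orientable.
Choose a minimal \(T\subseteq C\) without a long gap. Any two consecutive
gaps of \(T\) have total length at least \(h\), so \(|T|\le4\). We choose
\(i\) so that the pairs \(\{i-1,i\}\) and \(\{i+h,i+h+1\}\) avoid \(T\),
and every gap of \(T\) of length \(h-1\) contains one of them. There are at
most two such gaps. If there are two, the other gaps have total length
three, and we take \(i\) in the middle of one of the two. Otherwise a
longest gap offers at least eleven positions for \(\{i-1,i\}\), of which at
most eight make the second pair meet \(T\).

Pivot on the edge \(\{i,i+h\}\) and delete its ends. The cycle now has
length \(m-2\). Its labelling is obtained by merging each of the two pairs,
and the adjacencies to \(v\) within a pair are added modulo \(2\). Thus
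\(v\) still has an odd number of neighbours. They include \(T\), whose gaps
now have length at most \(h-2\). This smaller minor is not PU-orientable,
so \(G\) is not an obstruction.
\end{proof}

\section{Matrices with one undetermined entry}\label{sec:defects}

In this section and the next, \(V=R\sqcup\{u,v\}\). An integer
skew-symmetric matrix \(K\) on \(V\) is admissible if \(K-u\) and \(K-v\)
are PU. Its graph is \(G=K\bmod2\). It is defective if no change of
\(K_{uv}=-K_{vu}\) by an even integer makes it PU. Every entry of an
admissible matrix, apart from these two, lies in \(\{0,\pm1\}\).

For feasible \(F\subseteq R\), the matrix \(K*F\) is admissible. Changing
\(K_{uv}\) changes only the corresponding entry of \(K*F\), and by the same
amount. For \(i,j\in R\), put
\[
 \kappa(F)=(K*F)_{uv},\qquad \lambda_i=(K_{iu},K_{iv}),\qquad
 \langle i,j\rangle=K_{iu}K_{jv}-K_{iv}K_{ju}.
\]
Then \(\Pf(F,u,v)=\kappa(F)\Pf(F)\), and
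\begin{equation}\label{eq:four}
 \Pf(i,j,u,v)=K_{ij}K_{uv}-\langle i,j\rangle .
\end{equation}
In particular, an edge \(ij\) satisfies
\(|\kappa(\{i,j\})-\kappa(\varnothing)|=|\langle i,j\rangle|\le2\). We have
\(|\langle i,j\rangle|=2\) exactly when one of \(\lambda_i,\lambda_j\) is
\(\pm(1,1)\) and the other is \(\pm(1,-1)\).

\begin{lemma}\label{lem:defect}
Let \(K\) be admissible and defective. After a pivot on a feasible subset
of \(R\), there is a set \(Y\subseteq R\) of one of the following kinds.
\begin{enumerate}
\item[(i)] \(Y=\{i,j\}\), \(K_{ij}=0\), and \(\langle i,j\rangle=\pm2\).
\item[(ii)] \(Y\) is feasible, \(|Y|\le6\), and \(\kappa(\varnothing)\) and
\(\kappa(Y)\) are even and differ by \(2\).
\end{enumerate}
In both cases \(K[Y+u+v]\) is defective, both \(u\) and \(v\) have
neighbours in \(Y\), and \(G[Y]\) has at most three components.
\end{lemma}

\begin{proof}
The last sentence follows directly from (i) or (ii). Assume that no pivot
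produces (i). Let \(S\subseteq R\) be infeasible with \(\Pf(S,u,v)\ne0\).
Then \(K[S]\) has rank \(|S|-2\), so \(S=F+i+j\) with \(F\) feasible.
Applying \eqref{eq:four} to \(K*F\) gives \(|\Pf(S,u,v)|\le1\). This
Pfaffian does not depend on \(K_{uv}\).

Since \(K\) is defective, no set \(\{2k-1,2k,2k+1\}\) contains all values
of \(\kappa\). Say that two integers fit if they lie in one such set. The
possible \(k\) for a given value form an interval, so there are feasible
\(F,F'\subseteq R\) whose values do not fit. Choose them with
\(|F\triangle F'|\) minimum, and name them so that \(\kappa(F)\) is odd if
either value is. Pivot on \(F\), and put \(Y=F\triangle F'\). The graph
\(G[Y]\) is nonsingular and so has no isolated vertex. The value of each
nonempty proper feasible subset of \(Y\) fits both \(\kappa(\varnothing)\)
and \(\kappa(Y)\).

Suppose that \(\kappa(\varnothing)\) is odd. After an even shift, and
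switching \(u\) if necessary, \(\kappa(\varnothing)=-1\) and
\(\kappa(Y)\ge2\). Then \(|Y|\ge4\), and every edge \(ij\) of \(G[Y]\) has
value \(1\). So its ends have labels \(\pm(1,1)\) and \(\pm(1,-1)\). Since
(i) fails, all pairs with these labels are adjacent. Thus \(G[Y]\) is
complete bipartite and has binary rank two, a contradiction.

Both values are therefore even. They differ by \(2\), by \eqref{eq:four} if
\(|Y|=2\), and because the value of an edge fits both if \(|Y|>2\). It
remains to exclude \(|Y|>6\). In that case every nonempty proper feasible
subset of \(Y\) has an odd value. In particular, \(\langle i,j\rangle\) is
odd on every edge. The three nonzero values of \(\lambda_i\bmod2\) thus
partition \(Y\) into independent sets \(V_1,V_2,V_3\), possibly empty. Let
\(G'\) be the graph on \(Y\) obtained by complementing all adjacencies
between different classes. It is the Schur complement of \(\{u,v\}\) in
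\(G[Y+u+v]\) with the edge \(uv\) added. Hence a feasible
\(S\subseteq Y\) has an even value exactly when \(G'[S]\) is nonsingular.
In particular, \(G'\) is nonsingular. We obtain a contradiction by finding
a set of size four or six that is feasible in both graphs.

Suppose that \(i,j\) lie in one class and have incomparable neighbourhoods
in \(G[Y]\). Take \(k\) adjacent to \(i\) but not \(j\), and \(l\) adjacent
to \(j\) but not \(i\). Then \(\{i,j,k,l\}\) is feasible in both graphs.

Otherwise the neighbourhoods within each class form a chain. Neither graph
has an isolated vertex. So for each nonempty \(V_a\) there are vertices
\(l_a,k_a\in Y\setminus V_a\) that are adjacent in \(G\) to all of \(V_a\)
and to none of it, respectively. We cannot have both \(l_a\in V_b\) and
\(k_b\in V_a\). Say \(l_1\in V_2\). This rule forces, in turn,
\[
 k_2\in V_3,\quad l_3\in V_1,\quad k_1\in V_2,\quad l_2\in V_3,\quad
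 k_3\in V_1 .
\]
On these six vertices, \(G\) is the triangle \(l_1l_2l_3\) with a pendant
edge at each corner, and \(G'\) is the triangle \(k_1k_2k_3\) with a
pendant edge at each corner. Each has exactly one perfect matching, so the
set is feasible in both.
\end{proof}

A second entry is undetermined when deleting \(u\) creates adjacent twins.
Suppose that \(G\) is prime, that \(K\) is a PU signing of \(G-v\), and
that \(v\) and \(w\) are adjacent twins in \(G-u\). Exactly one of \(v,w\)
is adjacent to \(u\). Extend \(K\) to a matrix \(K(\eta,\varepsilon)\) on
\(V\) by
\[
 K_{vx}=K_{wx}\quad(x\in R-w),\qquad K_{uv}=K_{uw}+\eta,\qquad
 K_{vw}=\varepsilon .
\]
For odd integers \(\eta,\varepsilon\), this matrix reduces to \(G\) modulo
\(2\). Subtracting row and column \(w\) from row and column \(v\) gives,
for \(X\subseteq R-w\),
\begin{equation}\label{eq:twin}
\begin{aligned}
 \Pf(X,v)&=\Pf(X,w), &\Pf(X,u,v)&=\Pf(X,u,w)+\eta\Pf(X),\\
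 \Pf(X,v,w)&=\varepsilon\Pf(X),\qquad
 &\Pf(X,u,v,w)&=\eta\Pf(X,w)+\varepsilon\Pf(X,u).
\end{aligned}
\end{equation}
Let \(\Sigma_0\) be the set of ratios \(-\Pf(X,u,w)/\Pf(X)\), and let
\(\Sigma_1\) be the set of ratios \(-\Pf(X,w)/\Pf(X,u)\). In each case
\(X\) ranges over the subsets of \(R-w\) for which both Pfaffians are
nonzero. Both sets lie in \(\{\pm1\}\). For
\(\eta,\varepsilon\in\{\pm1\}\), the matrix \(K(\eta,\varepsilon)\) is
admissible, and
\begin{equation}\label{eq:twin-PU}
 K(\eta,\varepsilon)\text{ is PU}\iff
 \Sigma_0\subseteq\{\eta\}\text{ and }\Sigma_1\subseteq\{\eta\varepsilon\}.
\end{equation}

\section{Neutral pivots}\label{sec:neutral}

Let \(K\) be admissible, and let \(\{u,v\}\subseteq X\subseteq V\). A pivot
on a feasible set \(S\subseteq V\setminus X\) is \(X\)-neutral if its only
effect on \(K[X]\) is to change \(K_{uv}\) by an even integer. Such a pivot
preserves \(G[X]\) and the defectiveness of submatrices of \(K[X]\). An
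entry other than \(K_{uv}\) and \(K_{vu}\) is unchanged as soon as it is
unchanged modulo \(3\).

We use Olson's theorem \cite{Olson}: for a prime \(q\), every sequence of
\(d(q-1)+1\) elements of \(\Z_q^d\) has a nonempty subsequence with sum
zero.

Let \(W\) be one of \(R\), \(V-u\), \(V-v\), and assume that \(G[W]\) is
prime. Given an edge \(y_1y_2\) of \(G[R]\), define, for \(i,j\in W\),
\[
 \alpha_i=K_{y_1y_2}K_{iy_2},\qquad \beta_j=K_{y_1j},\qquad
 N_{ij}=K_{ij}-\alpha_i\beta_j .
\]
Regard \(N\) as a digraph with an arc \(i\to j\) whenever \(N_{ij}\ne0\),
allowing loops. If \(X_1\ni y_1\) and \(X_2\ni y_2\) are disjoint subsets of
\(W\), then \(K[X_1,X_2]\) has rank one exactly when \(N[X_1,X_2]=0\).
Consequently, a cut \((X_1,X_2)\) of a principal submatrix extends to a cut
of a larger one exactly when the latter contains no directed path from
\(X_1\) to \(X_2\).

\begin{lemma}\label{lem:short}
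Let \((X_1,X_2)\) be a cut of \(K[X\cap W]\) with \(y_i\in X_i\). After
\(X\)-neutral pivots, \(N\) has a directed path from \(X_1\) to \(X_2\)
with at most \(270\) interior vertices, all outside \(X\).
\end{lemma}

\begin{proof}
Since \(K[W]\) has no cut, there is a shortest path
\(x_1,z_1,\dots,z_m,x_2\) from \(X_1\) to \(X_2\). Its interior \(Z\) lies
in \(R\setminus X\). Assume that \(m\ge271\). We find a nonempty
\(S\subseteq Z\) whose pivot is \(X\)-neutral, and show that this pivot
produces a shorter path. By minimality, for \(1<i<m\),
\begin{equation}\label{eq:structure}
 K_{xz_i}=\alpha_x\beta_{z_i}\ \ (x\in X_1),\qquad
 K_{z_ix}=\alpha_{z_i}\beta_x\ \ (x\in X_2),\qquad
 K_{z_iz_j}=\alpha_{z_i}\beta_{z_j}\ \ (j\ge i+2).
\end{equation}

\emph{Blocks.}
Any four consecutive vertices of \(Z\) contain a directed cycle. Otherwise
the only arcs among them are the three path arcs, so \(N+N^T\) is
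nonsingular on them. This is impossible, since
\(N+N^T=-\alpha\beta^T-\beta\alpha^T\) has rank at most two. The vertex set
\(B\) of a shortest such cycle has \(\det N[B]\ne0\). Also
\(\det N[B]=\pm\det K[B+y_1,B+y_2]\), so this determinant is \(\pm1\) by
\eqref{eq:cayley}. Among \(z_2,\dots,z_{m-1}\), choose \(54\) runs of four
consecutive vertices, with a vertex left between successive runs. Choose
such a set \(B\) in each run, and call these sets blocks.

\emph{Transfer maps.}
Put \(U=V\setminus W\). For a union \(S\) of blocks, let \(\alpha,\beta\)
denote their restrictions to \(S\), and put \(\gamma=K[S,U]\). Consider the
system
\begin{equation}\label{eq:transfer}
 K[S]\xi=a\beta-b'\alpha-\gamma r,\qquad
 a'=a+\alpha^T\xi,\qquad b'=b-\beta^T\xi ,
\end{equation}
where \(a,b,a',b'\) are scalars and \(r\) is indexed by \(U\). For a single
block, the first equation becomes \(N[S]\xi=a\beta-b\alpha-\gamma r\). So
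\((a,b,r)\) determines \(\xi\), and
\(g_S(a,b,r)=(a',b',r)\) is a linear map with integer coefficients.

Now let \(S\) consist of blocks \(B_1,\dots,B_k\), in path order. Write
\(\xi_l\) for the part of \(\xi\) on \(B_l\), and put
\[
 a_l=a+\sum_{l'\le l}\alpha^T\xi_{l'},\qquad
 b_l=b'+\sum_{l'>l}\beta^T\xi_{l'} .
\]
By \eqref{eq:structure}, the rows of \(B_l\) in \eqref{eq:transfer} read
\(K[B_l]\xi_l=a_{l-1}\beta-b_l\alpha-\gamma r\). Thus \((a,b,r)\) again
determines the solution, and \(g_S=g_{B_k}\circ\dots\circ g_{B_1}\).

Write \(g_S(a,b,r)=(T_S(a,b)+t_Sr,\,r)\), where \(t_S\) is an integer
matrix with two rows and at most two columns. If \(r=0\), the identity
\(\xi^TK[S]\xi=0\) gives \(a'b'=ab\). An integer linear map that preserves
\(ab\) is plus or minus the identity, or plus or minus the interchange of
coordinates. These four maps form a group isomorphic to \(\Z_2^2\).

Apply Olson's theorem to \(18\) successive triples of blocks. This gives
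\(18\) unions of blocks with \(T_S=I\). For such unions the matrices \(t_S\)
add. Apply the theorem again, in \(\Z_3^4\), to the first nine and to the
last nine. We obtain nonempty unions \(S'\) and \(S''\), the first
preceding the second, each with \(T_S=I\) and \(t_S\equiv0\pmod3\).

\emph{Neutrality.}
Let \(S\) be \(S'\) or \(S''\). A kernel vector of \(K[S]\) solves
\eqref{eq:transfer} with \(a=b'=0\) and \(r=0\). Since \(T_S=I\), also
\(b=0\), and the vector is zero. Thus \(S\) is feasible.

For a column \(f\) indexed by \(X\), the pivot on \(S\) adds \(K[X,S]\xi\)
to \(K[X]f\), where \(K[S]\xi=-K[S,X]f\). By \eqref{eq:structure}, this is
the first equation of \eqref{eq:transfer} with
\[
 a=\sum_{x\in X_1}\alpha_xf_x,\qquad b'=\sum_{x\in X_2}\beta_xf_x,\qquad
 r=f[U].
\]
Hence \((\alpha^T\xi,-\beta^T\xi)^T=t_Sr\). The rows \(K[y_1,S]\) and
\(K[y_2,S]\) are \(\beta^T\) and \(\pm\alpha^T\). So the entries of \(t_S\)
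are, up to sign, the changes in \(K[\{y_1,y_2\},U]\). These changes are
divisible by \(3\) and therefore zero. Thus \(\alpha^T\xi=\beta^T\xi=0\) for
every \(f\). By \eqref{eq:structure}, no entry of \(K[X]\) with an index in
\(X\cap W\) changes.

Only \(K_{uv}\) can still change. We have \(K[S',S'']=\alpha\beta^T\), so
the solutions for \(S'\) and \(S''\) together form the solution for
\(S'\cup S''\). The same reasoning shows that this union is feasible, and
the changes in \(K_{uv}\) add. One of \(S'\), \(S''\), \(S'\cup S''\)
therefore gives an \(X\)-neutral pivot. Call that set \(S\).

\emph{The path becomes shorter.}
The matrix \(N[x_1+Z,Z+x_2]\) is triangular with nonzero diagonal. So the
submatrix of \(K\) with rows \(\{y_1,x_1\}\cup Z\) and columns
\(\{y_2,x_2\}\cup Z\) is nonsingular. Put \(Z'=Z\setminus S\). Taking a
Schur complement shows that the submatrix of \(K*S\) with rows
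\(\{y_1,x_1\}\cup Z'\) and columns \(\{y_2,x_2\}\cup Z'\) is nonsingular.
If \((X_1,X_2)\) extended to a cut of \((K*S)[(X\cap W)\cup Z']\), this
submatrix would have rank at most \(|Z'|+1\). Hence the new digraph has a
path from \(X_1\) to \(X_2\) with interior in \(Z'\). The graph on \(W\)
is still prime, so we can repeat the argument.
\end{proof}

\begin{lemma}\label{lem:prime-extension}
Let \(Q\subseteq X\cap W\), where \(|Q|\ge4\) and \(G[Q]\) is connected.
Suppose that \(G[Q]\) has at most one split and that, if it has one, some
edge of \(G[Q\cap R]\) crosses it. Put \(j=|(X\cap W)\setminus Q|\). After
\(X\)-neutral pivots, there is a set \(Q'\) such that
\[
 Q\subseteq Q'\subseteq W,\qquad G[Q']\text{ is prime},\qquad
 |Q'\setminus X|\le270(j+1).
\]
\end{lemma}

\begin{proof}
If \(K[Q]\) has no cut, take \(Q'=Q\) by Lemma~\ref{lem:unique}. Otherwise
let \((Q_1,Q_2)\) be its unique cut, and define \(N\) using a crossing edge
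\(y_1y_2\) of \(G[Q\cap R]\). Let \(X_1\) be the set reachable from \(Q_1\)
in \(N[X\cap W]\), and let \(X_2=(X\cap W)\setminus X_1\). As long as
\(Q_2\subseteq X_2\), apply Lemma~\ref{lem:short} and add the interior of
the resulting path to \(X\). The new vertices are all reachable, and so is
at least one former member of \(X_2\). After at most \(j+1\) rounds, a
vertex of \(Q_2\) is reachable.

Choose a minimal \(Q'\), between \(Q\) and the enlarged \(X\cap W\), to
which \((Q_1,Q_2)\) does not extend as a cut. Minimality makes \(G[Q']\)
connected. Suppose that \(K[Q']\) has a cut \((C,D)\). It does not restrict
to a cut of \(K[Q]\), so we may assume that \(|C\cap Q|\le1\). Choose
\(c\in C\) with a neighbour in \(D\). If \(C\) meets \(Q\), choose \(c\) in
\(Q\), which is possible because \(G[Q]\) is connected. All rows of
\(K[C,D]\) are multiples of row \(c\). Hence every cut of \(K[D+c]\) extends
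to \(Q'\), by putting all of \(C\) on the side of \(c\). The smaller set
\(D+c\) therefore has the defining property of \(Q'\), a contradiction. By
Lemma~\ref{lem:unique}, \(G[Q']\) is prime.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The size of an obstruction}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}(a)]
Suppose that \(G\) is an obstruction with vertex set \(V\) and
\(|V|>n_0\). Every pivot-equivalent graph is also an obstruction. By
Lemmas~\ref{lem:trichotomy}, \ref{lem:bipartite} and~\ref{lem:wheel}, we
may assume that (C) holds. Put \(R=V-u-v\). If \(G-u\) is not prime, let
\(\{v,w\}\) be the side of its split given by Lemma~\ref{lem:one-vertex}.
All subsequent pivots are on subsets of \(R\), so they preserve (C) and the
vertex \(w\). We keep the names \(K\) and \(G\) after each pivot.

\emph{A small defective submatrix.}
Both \(G-u\) and \(G-v\) have PU signings. By Lemma~\ref{lem:unique}, we
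can make them agree on \(R\). Together with a value of \(K_{uv}\) of the
correct parity, they form an admissible matrix \(K\) with graph \(G\). It
is defective, and Lemma~\ref{lem:defect} gives a set \(Y_0\).

If \(v,w\) are adjacent twins in \(G-u\), we choose \(K\) and \(Y_0\) more
carefully. Take \(K=K(1,1)\). By \eqref{eq:twin-PU}, one of
\(\Sigma_0,\Sigma_1\) equals \(\{\pm1\}\). If \(\Sigma_0\) does, then no odd
\(\eta\) keeps all the Pfaffians \(\Pf(X,u,v)\) in \eqref{eq:twin} within
\(\{0,\pm1\}\). Thus \(K-w\) is defective. If \(\Sigma_1\) does, the same
is true of the Pfaffians \(\Pf(X,u,v,w)\). Then \((K*\{w,w'\})-w\) is
defective, where \(w'\in R\) is a neighbour of \(w\), and we make this
pivot. In either case, applying Lemma~\ref{lem:defect} to \(K-w\) gives
\(Y_0\) with \(w\notin Y_0\).

Let \(Y_1\) be \(Y_0\), together with \(w\) if it is defined. Then
\(|Y_1|\le7\), and \(G[Y_1]\) has at most four components. All remaining
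pivots will be \((Y_1+u+v)\)-neutral.

\emph{A short odd cycle.}
Let \(O\) be a shortest odd cycle in \(G[R]\), and suppose that
\(|O|\ge450\). Then \(O\) contains an induced matching of \(142\) edges
avoiding \(Y_1\). The changes in \(K[Y_1+u+v]\) caused by pivots on these
edges add. There are at most \(35\) entries above the diagonal besides
\(K_{uv}\). By Olson's theorem, each half of the matching contains a
nonempty set of edges whose pivot leaves those entries unchanged modulo
\(3\). One of these two sets, or their union, also changes \(K_{uv}\) by an
even integer. This pivot is neutral, and the remaining vertices of \(O\)
form a shorter odd cycle. We may therefore assume that \(|O|\le449\).

If \(|O|\ge5\), then \(G[O]\) is prime. If \(|O|=3\), take a maximal clique
of \(G[R]\) containing a triangle. Some vertex \(y_0\in R\) outside it is
adjacent to a nonempty proper part of it. Choose the triangle \(O\) so that
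\(y_0\) has one or two neighbours in \(O\). Then \(G[O+y_0]\) has exactly
one split. Let \(Y=Y_1\cup O\), together with \(y_0\) if it is defined.

\emph{Connecting the pieces.}
The graph \(G[Y]\) has at most five components. If it is disconnected, take
a shortest path in \(G[R]\) joining two of them, with interior
\(z_1,\dots,z_m\). The vertices \(z_2,\dots,z_{m-1}\) have no neighbour in
\(Y\). If \(m\ge7\), a pivot on \(z_2z_3\), on \(z_5z_6\), or on both is
\((Y+u+v)\)-neutral and shortens the path. So we may assume that
\(m\le6\), and we add the path to \(Y\). After at most four such additions,
\(G[Y]\) is connected and \(|Y\setminus O|\le7+1+24=32\).

\emph{Prime extensions.}
Start with \(P=O\). While \(Y\not\subseteq P\), choose \(y\in Y\setminus P\)
with a neighbour in \(P\), beginning with \(y_0\) if \(O\) is a triangle.
Apply Lemma~\ref{lem:prime-extension} with
\[
 W=R,\qquad Q=P+y,\qquad X=P\cup Y\cup\{u,v\},
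\]
and replace \(P\) by \(Q'\). Lemma~\ref{lem:one-vertex} and the choice of
\(y_0\) supply the hypothesis on splits. At the end, \(G[P]\) is prime and
nonbipartite, \(Y\subseteq P\), and
\[
 |P|\le449+32+270(1+2+\dots+32)=143\,041 .
\]

Apply the lemma next with \(W=V-v\), \(Q=P+u\), and \(X=P+u+v\). It gives a
set \(P_u\supseteq P+u\) that induces a prime graph and has at most \(270\)
new vertices. If \(G-u\) is prime, apply it once more with \(W=V-u\),
\(Q=P+v\), and \(X=P_u+v\). This gives a set \(P_v\supseteq P+v\) that
induces a prime graph and has at most \(270\cdot271\) new vertices. If
\(G-u\) is not prime, put \(P_v=P+v\). In either case,
\[
 |P_u\cup P_v|\le143\,041+2+270+73\,170<n_0 .
\]

\emph{The contradiction.}
By minimality, \(G[P_u\cup P_v]\) has a PU signing \(L\).
Lemma~\ref{lem:unique} allows us to assume that \(L[P]=K[P]\). Applied to
\(P_u\), the same lemma gives \(L[u,P]=\pm K[u,P]\). If \(G-u\) is prime,
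it likewise gives \(L[v,P]=\pm K[v,P]\). Otherwise \(w\in P\), and
Lemma~\ref{lem:one-vertex} gives the same conclusion, except possibly at
the entry \(vw\) when \(v,w\) are adjacent twins in \(G-u\). In that case
\(w\notin Y_0\). After switching \(u\) and \(v\) as needed, the PU matrix
\(L[Y_0+u+v]\) thus differs from \(K[Y_0+u+v]\) only by an even change of
the entry \(uv\). This contradicts the defectiveness of \(K[Y_0+u+v]\).
\end{proof}

\subsection{Representations over other fields}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}(b)]
Let \(\F\) be algebraically closed, of characteristic other than two. We
prove by induction on the order that every representation \(L\) of a prime
graph \(G\) over \(\F\) is standard. This suffices, because a graph with a
representation that is not PU-orientable would have a prime obstruction,
also with a representation, as a minor. By Lemmas~\ref{lem:trichotomy},
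\ref{lem:bipartite} and~\ref{lem:wheel}, we may assume that (C) holds. Put
\(R=V(G)-u-v\), and scale \(L\) so that \(L-v\) is the image of a PU
signing.

\emph{Adjacent twins.}
Suppose that \(v\) has an adjacent twin \(w\) in \(G-u\). By
Lemma~\ref{lem:one-vertex}, we can scale \(v\) so that
\(L=K(\eta,\varepsilon)\) with \(\eta,\varepsilon\in\F\) and
\(\varepsilon\ne0\). If both terms on the right of a formula in
\eqref{eq:twin} involve nonzero Pfaffians, the set on its left is
infeasible in \(G\). Hence \(\eta=\sigma\) for all \(\sigma\in\Sigma_0\),
and \(\varepsilon=\eta\sigma\) for all \(\sigma\in\Sigma_1\). Each of these
two sets thus has at most one element. If one were empty,
\eqref{eq:twin-PU} would give two distinct PU signings of \(G\) that agree
on \(G-v\) and on the edges from \(v\) to \(R-w\). This contradicts
Lemma~\ref{lem:unique}. So \(\eta\) and \(\varepsilon\) are the signs
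required by \eqref{eq:twin-PU}, and \(L\) is standard.

\emph{One undetermined entry.}
In all other cases \(L-u\) is standard, by induction if \(G-u\) is prime
and by Lemma~\ref{lem:one-vertex} otherwise. By Lemma~\ref{lem:unique}, the
corresponding PU signing can be chosen to agree with that of \(G-v\) on
\(R\). A scaling that fixes a matrix on a connected nonbipartite graph is
constant and equal to \(\pm1\) there. So after scaling \(v\), the matrix
\(L\) agrees with an admissible matrix \(K\) with graph \(G\), except
possibly at the entry \(uv\).

Suppose that \(K\) is defective, and apply Lemma~\ref{lem:defect}. In case
(i), an infeasible set has Pfaffian \(\pm2\ne0\) in a pivot of \(L\). In
case (ii), the entry \(uv\) vanishes in two pivots of \(L\), although its
values in them differ by \(2\). Both are impossible. We may therefore take
\(K\) to be PU. If \(\kappa(F)=0\) for some feasible \(F\subseteq R\), then
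\((L*F)_{uv}=0\). This gives \(L_{uv}=K_{uv}\), as required.

\emph{Some value of \(\kappa\) is zero.}
Assume instead that \(\kappa\) takes only the values \(\pm1\). After any
pivot in \(R\), every edge \(ij\) of \(G[R]\) then has even
\(\langle i,j\rangle\). If \(\kappa\) is constant, negating \(K_{uv}\)
gives a second PU signing, contrary to Lemma~\ref{lem:unique}. Every
nonempty feasible set contains a feasible set with two fewer elements. So
after a pivot in \(R\), some edge has \(\langle i,j\rangle=\pm2\). Both
labels \(\pm(1,1)\) and \(\pm(1,-1)\) now occur. By \eqref{eq:four}, any two
vertices carrying these different labels are adjacent.

Since \(u,v\) are not twins, some label has exactly one nonzero coordinate.
Take a shortest path in \(G[R]\) from a vertex \(x\) with two nonzero
coordinates to a vertex \(i\) with exactly one. Its interior has label
zero, so pivots on its interior edges change no label. We can thus reduce
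it to length one or two. Length one would give an edge with odd
\(\langle x,i\rangle\), so the path is \(x,k,i\) with \(\lambda_k=0\).

Choose \(x'\) with \(\langle x,x'\rangle=\pm2\). It is adjacent to \(x\),
and neither \(x\) nor \(x'\) is adjacent to \(i\). If \(x'\) were adjacent
to \(k\), the infeasible sets \(\{k,x,x',u\}\) and \(\{k,x,x',v\}\) would
make \(\lambda_x\) and \(\lambda_{x'}\) proportional. So it is not. The
pivot on \(\{k,i\}\) then preserves the edge \(xx'\) and the label
\(\lambda_{x'}\), while it adds \(\pm\lambda_i\) to \(\lambda_x\). This
makes \(\langle x,x'\rangle\) odd, a contradiction.
\end{proof}

\subsection{Proof of the equivalence}

For \(X\subseteq E\), let \(\widehat X\) be whichever of \(X\) and \(X+p\)
has even size. Over any field, a skew-symmetric matrix \(K\) and a column
\(s\) satisfy
\begin{equation}\label{eq:border}
 \det(K+ss^T)[X]=\det\begin{pmatrix}K&s\\-s^T&0\end{pmatrix}[\widehat X];
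\end{equation}
see \cite[Lemma~2.29]{DK}. In particular, the feasible sets of
\(A^\sharp\) are the sets \(\widehat F\) with \(F\) feasible for \(A\).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Conditions 1 and 2 are equivalent by \cite[Theorem~1]{DZ}. By
\eqref{eq:border}, condition 4 says that \(A^\sharp\) has a representation
over a field of characteristic other than two. A PU signing is one, and
Theorem~\ref{thm:graphs}(b) gives the converse. Condition 1 implies
condition 3 by \eqref{eq:tucker}.

Suppose that condition 2 fails. By Theorem~\ref{thm:graphs}(a), some minor
\((A^\sharp*\widehat F)[X]\) with \(|X|\le n_0\) is not PU-orientable. The
graphs \(A^\sharp*\widehat F\) and \((A*F)^\sharp\) have the same feasible
sets, since \(\widehat{F\triangle Y}=\widehat F\triangle\widehat Y\). They
are therefore equal. The bordered lift of \((A*F)[X\cap E]\) thus contains
that minor as an induced subgraph. By the equivalence of conditions 1 and
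2, the matrix \((A*F)[X\cap E]\) has no real detector. So condition 3
fails.
\end{proof}

\begin{example}\label{ex:wheel}
Let \(A\) be the wheel with seven spokes. It is not PU-orientable, by
Lemma~\ref{lem:wheel}. Its minors of smaller order are circle graphs
\cite{BouchetCircle}, and circle graphs are PU-orientable
\cite{BouchetPU}. The bordered lift of a graph only adds an isolated
vertex. Thus \(A\) has order eight and no real detector, while every minor
of order at most seven has one.
\end{example}

\section{Applications to delta-matroids and ribbon bouquets}
\label{sec:applications}

Up to twisting, a binary even delta-matroid is the family of feasible sets
of a graph. It is regular exactly when that graph is PU-orientable
\cite[Section~2]{DZ}, and its minors correspond to the minors of the graph.

\begin{corollary}\label{cor:delta}
Regular even delta-matroids have finitely many excluded minors, each with
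at most \(n_0\) elements. An even delta-matroid is regular if and only if
it is binary and has a skew-symmetric representation over some field of
characteristic other than two.
\end{corollary}

\begin{proof}
Regular delta-matroids are binary, and a nonbinary delta-matroid has a
nonbinary minor with at most four elements \cite{BD}. For binary even
delta-matroids, both statements are Theorem~\ref{thm:graphs}.
\end{proof}

The second statement removes both the excluded-minor hypothesis and the
ordering of the field from the field criterion in \cite{JK}.

A bouquet is detectable if its framed intersection matrix has a real
detector. A bouquet minor is obtained by taking the partial dual at a
quasi-tree and then deleting loops.

\begin{corollary}\label{cor:bouquet}
A bouquet is detectable if and only if all its bouquet minors with at most
\(n_0\) edges are detectable. There are thus only finitely many minimal
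undetectable bouquets.
\end{corollary}

\begin{proof}
The quasi-trees are the feasible sets of the framed intersection matrix
\(A\), and partial duality at \(F\) replaces each quasi-tree \(X\) by
\(X\triangle F\) \cite[Section~2]{DK}. Hence the matrices of the bouquet
minors are the minors of \(A\). Apply Theorem~\ref{thm:main}.
\end{proof}

\section{Remaining questions}\label{sec:questions}

Put \(Q_A(\mathbf x)=\sum_X\det_2A[X]\prod_{i\in X}x_i\). This polynomial
is Hurwitz stable if it has no zero whose coordinates all have positive
real part. Deng and Zhang proved that a real detector makes \(Q_A\) Hurwitz
stable, and asked about the converse \cite[Question~1]{DZ}.

\begin{corollary}\label{cor:hurwitz}
If some \(A\) has Hurwitz stable \(Q_A\) and no real detector, then there
is such an \(A\) of order at most \(n_0\). In particular, the question is
decided by a finite computation.
\end{corollary}

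\begin{proof}
The polynomial of \((A*F)[X]\) is obtained from \(Q_A\) by inverting the
variables in \(F\), clearing denominators, and setting the variables
outside \(X\) to zero. Inversion preserves stability. So does the last
step, by Hurwitz's theorem, since the constant term is \(1\). Now apply
condition 3 of Theorem~\ref{thm:main}. Stability of a given integer
polynomial is decidable by real quantifier elimination.
\end{proof}

This computation is not practical with our value of \(n_0\). We know of no
obstruction with more vertices than the wheel in Example~\ref{ex:wheel}.

\begin{question}
Does Theorem~\ref{thm:main} hold with \(n_0=8\)?
\end{question}

\end{document}
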